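# A Folk Theorem with One-Sided Information and Interdependent Values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the perfect Bayesian equilibrium payoffs of patient players in discounted repeated games in which one player knows a persistent state that may enter everyone's payoffs. Under an interiority condition, the payoff set converges as the discount factor tends to one, and a geometric procedure generates the limit. Earlier characterizations of this limit require that players know their own payoffs. Without that requirement a new instrument appears: rare leaks of information, which deter deviations made in the same period. We solve an example in closed form. It shows that leaks are indispensable and that Nash and perfect Bayesian equilibria differ in the limit.

## 1 Introduction

The folk theorem describes what long-run relationships can achieve. If patient players know the game, they can attain every feasible payoff above their minmax values. Under a dimensionality condition, insisting on credible punishments costs nothing (Fudenberg and Maskin, 1986). In many relationships, however, one party knows something that matters to all. An expert knows which treatment his client needs, and a supplier knows the quality of his product.

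Punishment then becomes a matter of information. The harshest way to treat an uninformed player is to use the state against her. But using the state reveals it, and the informed player may prefer not to reveal it. The lowest credible payoff is therefore no longer a minmax value. It must be determined together with the equilibrium set, at all beliefs at once.

This paper solves that problem for one informed player, any number of uninformed players, and any finite set of states. We assume that the stage games have full dimension and that some fully revealing agreement is strictly incentive compatible and strictly individually rational. We prove that the set of perfect Bayesian equilibrium payoffs converges as the common discount factor tends to one. The limit is obtained by iterating an operator that does not involve the discount factor.

The operator has two familiar ingredients, incentive-compatible disclosure and nonrevealing play. The third ingredient is a *leak*. In each period the informed player takes a revealing action with small probability. He is willing to do so because he expects the others to comply. If someone deviates in that very period, he cannot take the information back, and the deviator faces the worst equilibrium at the new belief. A leak probability of the order of the discount rate suffices to offset the one-period gain from deviating.

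Leaks matter even in a two-state game. In our example, at prior $1/3$, nonrevealing play can hold the uninformed player to $1/3$. The procedure without leaks cannot push her below $1/6$. Her worst Nash payoff tends to $0$. Her worst perfect Bayesian payoff tends to $(1-\tanh\frac12)/6\approx0.09$.

**Related Literature.** The model is that of Aumann and Maschler (1995). Hart (1985) characterizes its Nash payoffs for two players without discounting and without sequential rationality. Bergin (1989) studies the structure of sequential equilibrium strategies. Limit results with discounting are due to Cripps and Thomas (2003) and Pęski (2008, 2014), all of whom assume that players know their own payoffs.

The closest paper is Pęski (2014). Given an open set of belief-free equilibrium payoffs, he generates the limit set by an algorithm and shows that all Nash payoffs are approximated by finitely revealing sequential equilibria. He allows several informed players, which we do not. We remove the assumption of known own payoffs in the one-sided case. To our knowledge, neither a characterization nor the existence of the limit was previously known there.

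Hörner and Lovo (2009) and Hörner, Lovo, and Tomala (2011) allow interdependent values but characterize only belief-free equilibria. Hörner, Takahashi, and Vieille (2015) study types that change over time. Luo and Wolitzky (2026) study purely informational externalities.

We use several ideas from earlier work. Disclosures and the treatment of zero-probability types are Hart's. Iterating disclosure and nonrevealing play, and creating slack by mixing with an interior belief-free payoff, are Pęski's. Bounding the payoff effect of revelation by the variance of beliefs goes back to Aumann and Maschler. Our constructions use self-generation (Abreu, Pearce, and Stacchetti, 1990) and the directional method of Fudenberg and Levine (1994) and Fudenberg, Levine, and Maskin (1994). Balzer and Schneider (2022) punish a deviator with a signal that is submitted before the deviation is seen. They have a device that hides the signal on the equilibrium path. Our players have none, so leaks must occur on the path.

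## 2 Setup

**Players and Information.** There are $N\ge2$ players and a finite set $K$ of states. The state $k$ is drawn once from $p\in\Delta(K)$ and is observed only by player 1, who is then of type $k$. Player $i$ has a finite action set $A_i$, with $|A_1|\ge2$. Stage payoffs are $u_i:A\times K\to[0,1]$, where $A=\prod_iA_i$. The range $[0,1]$ is a normalization. We extend $u_i$ linearly to lotteries and beliefs.

**Timing.** Each period begins with a public signal that is uniform on $[0,1]$. The players then act simultaneously. Actions are observed and payoffs are not. Players maximize average payoffs discounted by $\delta$. We write $\rho=1-\delta$.

**Solution Concept.** A perfect Bayesian equilibrium (PBE) consists of behavior strategies and a common belief after every public history. Only player 1's actions move the belief. It follows Bayes' rule whenever his action has positive probability under the current belief. After every history, each uninformed player and each type of player 1 plays optimally.

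**Payoff Vectors.** A payoff vector is $v=(v_1,v_2,\dots,v_N)\in\mathbb R^K\times\mathbb R^{N-1}$, where the block $v_1$ lists the payoffs of the types. We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the maximum norm, and $e_i$ for the unit vector of player $i\ge2$.

Let $E_\delta(p)$ be the set of PBE payoff vectors. It is convex because of the public signal, and continuation payoffs at belief $p'$ belong to $E_\delta(p')$. The vector of stage payoffs is
$$U(a,p)=\big((u_1(a,k))_{k\in K},\,u_2(a,p),\dots,u_N(a,p)\big).$$
Let $C(p)$ be the cone of nonnegative vectors that vanish except in the coordinates of types with $p(k)=0$. Define
$$V(p)=\operatorname{co}U(A,p)+C(p),\qquad \hat E_\delta(p)=E_\delta(p)+C(p).$$

**Minmax Values.** For every player $i$, let
$$m_i(p)=\min_{\alpha_{-i}\in\prod_{j\ne i}\Delta(A_j)}\ \max_{a_i}\ u_i(a_i,\alpha_{-i},p).$$
Player 1 can ignore his type and play a myopic best reply for the payoff function $u_1(\cdot,q)$. Hence
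$$q\cdot v_1\ge m_1(q)\qquad\text{for all }q\in\Delta(K),\ v\in E_\delta(p).\tag{1}$$

**Assumption 1.**

(i) For each $k$, the set $\operatorname{co}\{(u_i(a,k))_{i\le N}:a\in A\}$ has nonempty interior in $\mathbb R^N$.

(ii) There are lotteries $\gamma^k\in\Delta(A)$ such that, for all states $k$ and $l\ne k$, all $i\ge2$, and all $q\in\Delta(K)$,
$$u_1(\gamma^k,k)>u_1(\gamma^l,k),\qquad u_i(\gamma^k,k)>m_i(k),\qquad \sum_kq(k)u_1(\gamma^k,k)>m_1(q).$$

Here and below, we identify a state with the belief concentrated on it.

### 2.1 Discussion

**Interiority.** Assumption 1 requires that the constraints describing belief-free equilibria can be met strictly. It corresponds to the open-set assumption of Pęski (2014) and survives small payoff perturbations. It does exclude some games, such as zero-sum games and games in which two types have identical preferences. We use it only to show that no equilibrium payoff lies far from our set.

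**Types with Probability Zero.** A type who has been ruled out no longer affects anyone's incentives. His payoff still matters, because he could have imitated another type earlier. An upper bound on that payoff is enough, which is why we add $C(p)$. If $p$ has full support, then $\hat E_\delta(p)=E_\delta(p)$.

**Off-Path Beliefs.** We allow arbitrary beliefs after an unexpected action of player 1. Our constructions, however, never enlarge the support of the belief. The results are thus unchanged if that restriction is imposed.

## 3 Analysis

### 3.1 Main Result

Let $X$ be a correspondence from beliefs to sets of payoff vectors. Think of $X(p)$ as the payoffs already known to be attainable at $p$. The worst punishment they offer against player $i\ge2$ is
$$\ell_i^X(p)=\inf\{x_i:x\in X(p)\},\qquad\inf\emptyset=+\infty.$$
There are two ways to obtain further payoffs.

**Definition 1 (Disclosure).** A *disclosure* from $X$ at $p$ is a finite family $(\pi_s,p_s,x_s)$ with $\pi_s>0$, $\sum_s\pi_s=1$, $\sum_s\pi_sp_s=p$, and $x_s\in X(p_s)$, in which the block $x_{s,1}$ is the same for all $s$. Its *value* is $\sum_s\pi_sx_s$.

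**Definition 2 (Support).** A vector $v$ is *supported* by $X$ at $p$ if

- **(S1)** $v\in\operatorname{int}\operatorname{co}(X(p)\cup V(p))$,
- **(S2)** $q\cdot v_1>m_1(q)$ for all $q\in\Delta(K)$,

and each player $i\ge2$ is *deterred*, meaning that one of the following holds:

- **(D1)** $v_i>\ell_i^X(p)$.
- **(D2)** $v_i>m_i(p)$.
- **(D3)** There are $\sigma\in(0,1)$, a mixed profile $\alpha_{-i}$ in which $\alpha_1$ does not have full support, and a disclosure from $X$ at $p$ with $x_{s,1}=v_1$, such that
$$v_i>\max\Big\{\sigma f+(1-\sigma)\sum_s\pi_sx_{s,i},\ \ \sigma d+(1-\sigma)\sum_s\pi_s\ell_i^X(p_s)\Big\},\tag{2}$$
where $f=\min_{a_i}u_i(a_i,\alpha_{-i},p)$ and $d=\max_{a_i}u_i(a_i,\alpha_{-i},p)$.

Condition (D3) describes a leak. Player $i$ is asked to take her worst action until the leak occurs, and $\sigma$ is the discounted waiting time. The first term in (2) is her payoff from complying. The second is her payoff from always deviating. Player 1 needs an otherwise unused action with which to leak.

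Let $\Phi X(p)$ be the convex hull of all disclosure values and all supported vectors at $p$. The operator $\Phi$ is monotone, and trivial disclosures give $X\subseteq\Phi X$. Starting from the empty correspondence, define
$$F(p)=\bigcup_{n\ge1}(\Phi^n\emptyset)(p).$$

**Proposition 1.** *Suppose Assumption 1 holds and $p$ has full support. As $\delta\to1$, the set $E_\delta(p)$ converges in Hausdorff distance to the closure of $F(p)$. Every compact subset of $F(p)$ lies in $E_\delta(p)$ for all $\delta$ close to one.*

The two inclusions are Propositions 2 and 3 below. We first record the basic properties of $F$.

**Lemma 1.** *Each $F(p)$ is open and convex, $F(p)+C(p)\subseteq F(p)$, and $\Phi F=F$. Every $v\in F(p)$ satisfies (S2) and has $v_i\in[0,1]$ for $i\ge2$. Under Assumption 1, there are $r\in(0,1)$ and an affine map $z:\Delta(K)\to[0,1]^K\times[0,1]^{N-1}$, with constant first block $z_1$, such that $z(p)+y\in F(p)$ whenever $\|y\|\le r$.*

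*Proof.* Openness, convexity, invariance under $C(p)$, (S2), and the bounds all pass from $X$ to $\Phi X$. For openness, shift all $x_s$ in a disclosure by the same small vector and note that all inequalities are strict. For invariance, use $C(p)\subseteq C(p_s)$. These properties also pass to increasing unions.

A disclosure from $F$ uses finitely many points of $F$. The same is true of (S1) and of the strict inequalities in (D1) and (D3). These points belong to some $\Phi^n\emptyset$, so $\Phi F=F$.

Under Assumption 1, perturb each $\gamma^k$ to have full support. Set $z_1(k)=u_1(\gamma^k,k)$ and $z_i(p)=\sum_kp(k)u_i(\gamma^k,k)$. By (i), lotteries near $\gamma^k$ attain all state-$k$ payoffs near those of $\gamma^k$. By (ii), they give each type $l\ne k$ strictly less than $z_1(l)$. Thus $z(k)\in\operatorname{int}V(k)$. Since $z(k)$ satisfies (S2) and (D2), it lies in the open set $F(k)$. Choose $r$ that works at each of these beliefs. Full disclosure extends the conclusion to every $p$. ∎

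#### Attaining the Limit

A *stage plan* at $p$ specifies a mixed action for each uninformed player and each type in the support of $p$. It assigns to each $a_1$ a belief $p(a_1)$ whose support lies in that of $p$, using Bayes' rule where possible. It assigns to each $a$ a *promise* $w(a)$, which is a payoff vector.

Let each player or type evaluate $a$ by $\rho$ times the stage payoff plus $\delta$ times his or her coordinate of $w(a)$. The plan *generates* $x$ if no action gives any uninformed player or any type in $K$ more than the corresponding coordinate of $x$, and prescribed actions give exactly that amount.

**Lemma 2.** *Let $X$ have a bounded graph. Suppose each $x\in X(p)$ is a finite convex combination of vectors that either lie in $\hat E_\delta(p)$ or are generated at $p$ with promises $w(a)\in X(p(a_1))\cup\hat E_\delta(p(a_1))$. Then $X\subseteq\hat E_\delta$.*

*Proof.* Let the public signal select a component of the convex combination. Follow its stage plan and repeat with the resulting promise. Once a vector in $\hat E_\delta$ is reached, switch to a corresponding equilibrium. Until then, types outside the support play optimal replies. These exist because actions are finite and payoffs are discounted. They affect nobody's incentives because supports do not grow.

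Iterate the equalities and inequalities in the definition of generation. The promises on branches that have not switched are bounded, so their discounted contribution vanishes. Prescribed play therefore delivers the promise to the uninformed players and to the types in the support, and no strategy gives anyone more than the promise. This holds after every history. ∎

**Proposition 2.** *For every $p$, each compact subset of $F(p)$ lies in $\hat E_\delta(p)$ for all $\delta$ close to one.*

*Proof.* Let $G(p)$ consist of the vectors that have a fixed neighborhood contained in $\hat E_\delta(p)$ for all $\delta$ close to one. This set is open and convex, and its compact subsets eventually lie in $\hat E_\delta(p)$. By monotonicity of $\Phi$, it suffices to show $\Phi G\subseteq G$.

**Step 1: Disclosures.** Consider a disclosure from $G$ with two branches, and a small vector $y$. Assign an action to each branch, and let type $k$ choose the action of branch $s$ with probability $\pi_sp_s(k)/p(k)$. Treat all other actions of player 1 as indicating the first branch. The uninformed players take any actions. On branch $s$, promise
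$$w(a)=\big(x_s+y-\rho U(a,p_s)\big)/\delta.$$
Everyone is indifferent among all actions, and the plan generates the value of the disclosure plus $y$. For small $y$ and $\rho$, the promises lie in fixed compact subsets of $G(p_s)$. By Lemma 2, the value lies in $G(p)$. Induction on the number of branches covers all disclosures.

**Step 2: Reduction to directions.** Let $v$ be supported by $G$ at $p$. Choose a finite set $Y\subseteq G(p)$ with $v\in\operatorname{int}\operatorname{co}(Y\cup V(p))$. For each $i$ who satisfies (D1), include in $Y$ a point whose $i$th coordinate is below $v_i$.

Let $B$ and $B'$ be the closed Euclidean balls around $v$ with radii $\beta$ and $2\beta$. Take $\beta$ so small that the properties just listed, (S2), and (D2) where it applies hold throughout $B'$. Case 3 below adds finitely many further upper bounds on $\beta$. Write $H_S$ for the support function of a set $S$. Let $\Psi$ be the compact set of unit vectors $\psi$ with $H_Y(\psi)\le H_B(\psi)$.

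*Claim.* For each $\psi\in\Psi$ there are $c,M>0$ with the following property for all small $\rho$. Every $x\in B'$ is generated at $p$ by a finite succession of stage plans. Each branch ends either with a promise in $\hat E_\delta$ at the current belief, or with belief $p$ and a promise $x'$ satisfying
$$|x'-x|\le M\rho,\qquad\psi\cdot(x'-x)\le-c\rho.\tag{3}$$

Suppose the claim holds. For a unit vector $\psi'$ within $c/(2M)$ of $\psi$, apply it to $x=v+(\beta+c\rho/4)\psi'$. Then $\psi'\cdot(x'-x)\le-c\rho/2$, so
$$|x'-v|^2\le\beta^2-\beta c\rho/2+O(\rho^2).$$
Thus $x'\in B$ for small $\rho$, while $\psi'\cdot x>H_B(\psi')$. Finitely many such neighborhoods cover $\Psi$, so one bound on $\rho$ works for all directions. The convex hull of $Y$ and these points $x$ has a strictly larger support function than $B$ in every direction, and hence contains $B$. Lemma 2, applied to $B$ and the intermediate promises, gives $B\subseteq\hat E_\delta(p)$. Therefore $v\in G(p)$.

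**Step 3: Proof of the claim.** Say that $\psi$ *points against* player $i$ if it is nonpositive and vanishes outside the coordinates of $i$.

*Case 1: $\psi$ points against nobody.* Since $B'\subseteq\operatorname{int}\operatorname{co}(Y\cup V(p))$ and $\psi\in\Psi$, there are $a^*\in A$ and $g\in U(a^*,p)+C(p)$ with $\psi\cdot g>H_{B'}(\psi)$. Prescribe $a^*$ and keep the belief at $p$. For every player $j$, there is a vector $t^j$ with $\psi\cdot t^j\le0$ whose coordinates for $j$ are at most $-1$. Promise $(x-\rho g+\rho t^j)/\delta$ after a unilateral deviation by $j$, and $(x-\rho g)/\delta$ otherwise. This plan generates $x$ and satisfies (3).

*Case 2: $\psi$ points against $i$, and either $i=1$ or (D2) holds.* If $i=1$, let $q\in\Delta(K)$ be proportional to $-\psi_1$. Otherwise let $q=p$. Prescribe a type-independent profile in which $\alpha_{-i}$ attains $m_i(q)$, and keep the belief at $p$. Promise
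$$w_i(a)=\big(x_i-\rho U_i(a_i,\alpha_{-i},p)\big)/\delta,\qquad w_j(a)=\big(x_j-\rho U_j(a,p)\big)/\delta\quad(j\ne i).$$
Everyone is indifferent. Condition (3) follows from (S2) or (D2).

*Case 3: $\psi=-e_i$ and (D2) fails.* Since $\psi\in\Psi$, our choice of $Y$ rules out (D1). Hence (D3) holds. Let $a_i^*$ attain $f$, let $a_1^\circ$ be an action outside the support of $\alpha_1$, and put $\nu=(1-\sigma)/\sigma$. Choose $y_s\in G(p_s)$ with $y_{s,i}<x_{s,i}$ such that (2) holds with $y_{s,i}$ in place of $\ell_i^G(p_s)$.

Let $(\phi_s)$ be the probability vector proportional to $\pi_s(x_{s,i}-y_{s,i})$. The numbers $\phi_s(f-d)+\nu\pi_s(x_{s,i}-y_{s,i})$ all have the same sign. Thus (2) gives
$$\sum_s\max\{\phi_sf+\nu\pi_sx_{s,i},\ \phi_sd+\nu\pi_sy_{s,i}\}<(1+\nu)v_i.\tag{4}$$
Perturb the $\phi_s$ to positive rationals $n_s/n$ that sum to one and preserve (4). For small $\beta$, (4) also holds with $x_i$ in place of $v_i$ for all $x\in B'$. Put $\nu_s=\nu\pi_s/\phi_s$.

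We use a block of $n$ periods, of which $n_s$ are assigned to $s$. Player $i$ plays $a_i^*$. The others follow $\alpha_{-i}$, except that player 1 may leak by playing $a_1^\circ$, which ends the block. Viewed from the start of the block, type $k$ leaks in a given period assigned to $s$ with probability $\rho\nu_sp_s(k)/p(k)$. Such a leak leads to belief $p_s$. Every other action is read as the absence of a leak.

Each type in the support of $p$ leaks during the block with the same total probability $n\rho\nu$. Without a leak, the belief therefore stays within $O(\rho)$ of $p$ and returns exactly to $p$ at the end.

We define promises recursively, starting from $x$. Consider a period assigned to $s$ with current promise $x^\circ$.

- After a leak together with $a_i\ne a_i^*$, promise $y_s$.
- After every other profile, promise player 1 the block $(x_1^\circ-\rho u_1(a,\cdot))/\delta$. This makes all types indifferent.
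- After a leak together with $a_i^*$, promise each $j\ge2$ the amount $x_{s,j}$.
- Without a leak, promise each $j\ge2$ the amount, depending only on $a_j$, that makes $a_j$ worth exactly $x_j^\circ$.

This plan generates $x^\circ$. The conditional probability of a leak is $\rho\nu_s+O(\rho^2)$, so without a leak the promise moves by $O(\rho)$ per period. After a leak it equals $y_s$ or is within $3\beta$ of $x_s$. It thus lies in $\hat E_\delta(p_s)$ if $\beta$ and $\rho$ are small.

Without a leak, the promise to $i$ changes by
$$\rho\big[(1+\nu_s)x_i-u_i(a_i,\alpha_{-i},p)-\nu_s\zeta\big]+O(\rho^2),$$
where $\zeta=x_{s,i}$ if $a_i=a_i^*$ and $\zeta=y_{s,i}$ otherwise. By (4), the sum of these changes over the block exceeds a fixed positive multiple of $\rho$, whatever actions are played. This proves (3). ∎

#### Bounding the Limit

In an arbitrary equilibrium, an action both reveals information and produces payoffs, whereas $\Phi$ separates these roles. The separation creates errors of order $\rho$ in each period. Punishment levels are endogenous, so the errors could accumulate over successive deviations.

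We control them by carrying two kinds of slack through an induction. The first lets us adjust player 1's payoffs and raise those of the others. The second is much smaller and lets us lower the payoff of one uninformed player. We make the second convex in the belief, so that revelation itself creates slack.

**Proposition 3.** *Suppose Assumption 1 holds, and let $\varepsilon\in(0,1/2)$. For all $\delta$ close to one, all $p$, and all $v\in E_\delta(p)$,*
$$(1-\varepsilon)v+\varepsilon z(p)\in F(p).$$

*Proof.* Write $\ell_i=\ell_i^F$ and set
$$R=\varepsilon r/2,\qquad L=100/R^2,\qquad h(p,t)=\eta\,(1+|p|^2+t^2).$$
We first choose $\eta\in(0,r/6)$ small and then $\rho$ small given $\eta$. These choices, and the constants in $O(\cdot)$, depend only on the game and $\varepsilon$.

For a vector $v$ attached to belief $p$, write $v^\lambda=\lambda v+(1-\lambda)z(p)$. Let $S(\lambda)$ be the following statement about all $p$ and all $v\in E_\delta(p)$:

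- **(a)** $v^\lambda+y\in F(p)$ for all $y\in[-R,R]^K\times[0,R]^{N-1}$.
- **(b)** For each $i\ge2$, some $x\in F(p)$ has $x_1=v_1^\lambda$, $x_i=v_i^\lambda-h(p,v_i)$, and $x_j\ge v_j^\lambda$ for $j\ne1,i$.

Lemma 1 gives $S(r/2)$. We show that $S(\lambda)$ implies $S(\lambda')$ whenever
$$r/2\le\lambda\le\lambda'\le\min\{1-\varepsilon,\ \lambda(1+\varepsilon\rho/2)\}.$$
Finitely many such steps give $S(1-\varepsilon)$, and hence the proposition.

**Step 1: Decomposition.** Put
$$\sigma=\lambda'\rho,\qquad\kappa=\delta\lambda'/\lambda,\qquad\tau=1-\sigma-\kappa.$$
Then $\sigma+\tau\le\rho$ and $\tau=\rho(1-\lambda')-\delta(\lambda'/\lambda-1)\ge\varepsilon\rho/2$. In particular, $\tau r\ge R\rho$.

Every $v\in E_\delta(p)$ is the mean, and hence a finite convex combination, of equilibrium payoffs conditional on the first public signal. Since $F(p)$ and $h$ are convex, we may fix that signal.

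Let $\alpha_{-1}$ be the first-period mixed actions of the uninformed players. Let $\alpha_1$ be the distribution of player 1's action, averaged over types. Let $s$ range over his actions with $\pi_s=\alpha_1(s)>0$. Write $p_s$ for the posterior after $s$ and $w_s\in E_\delta(p_s)$ for the expected continuation vector. Put $U_s=U(s,\alpha_{-1},p_s)$ and $v_s=\rho U_s+\delta w_s$. Equilibrium implies
$$(v_1-v_{s,1},0,\dots,0)\in C(p_s),\qquad\sum_s\pi_sv_{s,j}=v_j\quad(j\ge2).\tag{5}$$
Direct calculation gives
$$v_s^{\lambda'}=\sigma U_s+\kappa w_s^\lambda+\tau z(p_s),\qquad\text{so}\qquad\|v_s^{\lambda'}-w_s^\lambda\|\le\rho.\tag{6}$$

**Step 2: Proof of (a).** For $y$ as in (a),
$$v_s^{\lambda'}+y=\sigma U_s+\kappa(w_s^\lambda+y)+\tau\Big(z(p_s)+\frac{1-\kappa}{\tau}\,y\Big).$$
The two vectors in parentheses lie in the open set $F(p_s)$, by $S(\lambda)$ and Lemma 1. Thus (S1) holds at $p_s$. By (1) applied to $w_s$, and because $q\cdot z_1\ge m_1(q)+r$,
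$$q\cdot(v_{s,1}^{\lambda'}+y_1)\ge m_1(q)-\rho+\varepsilon r-R>m_1(q).$$
For $j\ge2$ and $\rho<\eta$, (6) and part (b) of $S(\lambda)$ give
$$v_{s,j}^{\lambda'}+y_j>w_{s,j}^\lambda-\eta\ge\ell_j(p_s).$$
Hence $v_s^{\lambda'}+y\in F(p_s)$. By (5), adding an element of $C(p_s)$ makes its first block equal to $v_1^{\lambda'}+y_1$. The resulting disclosure has value $v^{\lambda'}+y$. This proves (a).

For (b), fix $i\ge2$ and put $T=v_i^{\lambda'}-h(p,v_i)$. From now on, $j$ denotes players other than $1$ and $i$. It suffices to find a point as in (b) with $x_i\le T$, since we can then mix it with $v^{\lambda'}\in F(p)$.

**Step 3: Adjustable continuations.** Put $\vartheta=(L+4)\rho/R$ and define $c_s$ by
$$(1-\sigma)c_s=\kappa\big[w_{s,i}^\lambda-(1-\vartheta)h(p_s,w_{s,i})\big]+\tau\big[z_i(p_s)-r\big].$$
We claim that whenever $\|\xi-v_1^{\lambda'}\|\le L\rho$, there is $x_s(\xi)\in F(p_s)$ with
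$$x_{s,1}(\xi)=\xi,\qquad x_{s,i}(\xi)=c_s,\qquad x_{s,j}(\xi)\ge w_{s,j}^\lambda+L\rho.\tag{7}$$

Define $\xi'$ by $\kappa\xi'+\tau z_1=(1-\sigma)\xi$. Then $\|\xi'-\xi\|\le3\rho$. By (6), we can write
$$\xi'=w_{s,1}^\lambda+(v_1^{\lambda'}-v_{s,1}^{\lambda'})+\vartheta y_1\qquad\text{with }\|y_1\|\le R.$$
Set $y_i=0$ and $y_j=R$. Mix $w_s^\lambda+y$, with weight $\vartheta$, and the point that (b) provides for $w_s$, with weight $1-\vartheta$. Add $v_1^{\lambda'}-v_{s,1}^{\lambda'}$ to the first block. The result $x'$ lies in $F(p_s)$ and has $x'_1=\xi'$ and $x'_j\ge w_{s,j}^\lambda+(L+4)\rho$. The point
$$x_s(\xi)=\frac{\kappa x'+\tau(z(p_s)-re_i)}{1-\sigma}$$
then satisfies (7).

**Step 4: Two inequalities.** Define
$$\bar u=u_i(\alpha,p),\quad d=\max_{a_i}u_i(a_i,\alpha_{-i},p),\quad\bar c=\sum_s\pi_sc_s,\quad\bar\ell=\sum_s\pi_s\ell_i(p_s),$$
$$Q=\sum_s\pi_s|p_s-p|^2,\qquad Q'=\sum_s\pi_s(w_{s,i}-v_i)^2.$$
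We show that
$$\sigma\bar u+(1-\sigma)\bar c\le T-R\rho/2-\eta(Q+Q')/2,\tag{8}$$
$$\sigma d+(1-\sigma)\bar\ell\le T-R\rho/2.\tag{9}$$

Evaluating stage payoffs at $p$ rather than $p_s$ changes their average by at most $\sqrt{|K|Q}$. Moreover,
$$\rho\sqrt{|K|Q}\le\eta Q/2+|K|\rho^2/(2\eta).\tag{10}$$
Since $|\sum_s\pi_sw_{s,i}-v_i|\le\rho$, we have
$$\sum_s\pi_sh(p_s,w_{s,i})\ge h(p,v_i)+\eta(Q+Q')-2\eta\rho.$$
Combine these bounds with (5), (6), $\tau r\ge R\rho$, and $\kappa(1-\vartheta)=1-O(\rho)$. The left side of (8) is then at most
$$T-R\rho-\eta(Q+Q')/2+O(\eta\rho+\rho^2/\eta).$$
Our choice of $\eta$ and $\rho$ makes the last term at most $R\rho/2$. This proves (8).

For (9), let $i$ play an action that attains $d$ in the first period. Let $d'\ge d-\sqrt{|K|Q}$ be her true expected stage payoff. Let $\tilde w_s\in E_\delta(p_s)$ be the expected continuation after $s$, and put $\tilde w=\sum_s\pi_s\tilde w_{s,i}$. Equilibrium implies
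$$D:=v_i-\rho d'-\delta\tilde w\ge0.$$
Then $\tilde w\ge v_i-D-\rho$, and so $\tilde w^2\ge v_i^2-2(D+\rho)$. Mixing the point that (b) provides for $\tilde w_s$ with $z(p_s)-re_i$ gives
$$(1-\sigma)\ell_i(p_s)\le\kappa\big[\tilde w_{s,i}^\lambda-h(p_s,\tilde w_{s,i})\big]+\tau\big[z_i(p_s)-r\big].$$
Average over $s$ and use Jensen's inequality and (10). The left side of (9) is at most
$$T-R\rho-(\lambda'-2\eta)D+O(\eta\rho+\rho^2/\eta).$$
Since $\lambda'\ge r/2>2\eta$, this proves (9).

**Step 5: A candidate.** Define $\xi$ by $\sigma U_1(\alpha,p)+(1-\sigma)\xi=v_1^{\lambda'}$. Then $\|\xi-v_1^{\lambda'}\|\le2\rho$. The value $\bar x$ of the disclosure $(\pi_s,p_s,x_s(\xi))$ lies in $F(p)$. Hence $\sigma U(\alpha,p)+(1-\sigma)\bar x$ satisfies (S1). Its first block is $v_1^{\lambda'}$. Its $i$th coordinate is below $T$ by (8). By (6) and (7), its $j$th coordinate is at least
$$(1-\rho)\big(v_j^{\lambda'}+(L-1)\rho\big)\ge v_j^{\lambda'}.$$

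Mix this vector with $v^{\lambda'}$ to obtain $x^*$ with $x_i^*=T$. Since $v^{\lambda'}$ lies in the open set $F(p)$, the point $x^*$ satisfies (S1), (S2), and (D1) for every $j$. If $i$ is deterred at $x^*$, then (b) follows. She is deterred in two cases.

First, if $T>d$, then (D2) holds.

Second, suppose some action of player 1 has probability less than $R/4$ under $\alpha_1$. Move its mass to another action. This changes stage payoffs by less than $R/4$. By (8) and (9), condition (D3) holds with the modified profile, the weight $\sigma$, and the disclosure $(\pi_s,p_s,x_s(v_1^{\lambda'}))$.

**Step 6: The remaining case.** Suppose $T\le d$ and $\pi_s\ge R/4$ for all $s$. If $\bar c\le T$, the value of the disclosure $(\pi_s,p_s,x_s(v_1^{\lambda'}))$ proves (b). Assume therefore that $\bar c>T$. We disclose first and lower the payoff of $i$ afterwards.

Inequality (9) gives $\bar\ell<T$. Inequality (8) gives
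$$(1-\sigma)(\bar c-T)+R\rho/2+\eta(Q+Q')/2\le\sigma(T-\bar u)\le\rho.$$
Thus $\bar c-T\le2\rho$, $T-\bar u\ge R/2$, and $Q+Q'\le2\rho/\eta$. Because $\pi_s\ge R/4$, both $|p_s-p|$ and $|w_{s,i}-v_i|$ are $O(\sqrt{\rho/\eta})$ for every $s$. By the definition of $c_s$, so is $|c_s-T|$. For small $\rho$, it follows that
$$c_s-u_i(\alpha,p_s)\ge R/4.$$

Openness gives $c_s>\ell_i(p_s)$. Define
$$c_s'=c_s-\frac{\bar c-T}{\bar c-\bar\ell}\big(c_s-\ell_i(p_s)\big),\qquad\omega_s=\frac{c_s-c_s'}{c_s-u_i(\alpha,p_s)}.$$
Then $c_s'>\ell_i(p_s)$ and $\sum_s\pi_sc_s'=T$. Also $0\le c_s-c_s'\le8\rho/R$, so $0\le\omega_s\le32\rho/R^2$.

Choose $\xi_s$ so that
$$x_s'=\omega_sU(\alpha,p_s)+(1-\omega_s)x_s(\xi_s)$$
has first block $v_1^{\lambda'}$. This is possible because it requires only $\|\xi_s-v_1^{\lambda'}\|\le2\omega_s\le L\rho$. The point $x_s'$ satisfies (S1) and (S2) at $p_s$. Its $i$th coordinate is $c_s'$. Its $j$th coordinate is at least
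$$w_{s,j}^\lambda+L\rho/2-\omega_s\ge w_{s,j}^\lambda+\rho,$$
which exceeds $\ell_j(p_s)$ and is at least $v_{s,j}^{\lambda'}$. Every uninformed player therefore satisfies (D1), and $x_s'\in F(p_s)$. The value of the disclosure $(\pi_s,p_s,x_s')$ proves (b). ∎

*Proof of Proposition 1.* With full support, $\hat E_\delta(p)=E_\delta(p)$. The set $F(p)$ is nonempty by Lemma 1 and bounded by Proposition 2. By Proposition 2, $E_\delta(p)$ eventually contains any compact subset of $F(p)$, in particular a finite $\varepsilon$-net. By Proposition 3, $E_\delta(p)$ eventually lies within $\varepsilon$ of $F(p)$. ∎

#### Optimal Punishments

We now compute a worst equilibrium payoff. We drop the normalization of payoffs to $[0,1]$, since all definitions are invariant under a common positive affine transformation.

**Example 1.** There are two states, $k\in\{0,1\}$, and $p$ is the probability of state 1. An expert chooses a treatment $a_1\in\{0,1\}$. A client chooses $(g,c)\in\{0,1\}^2$. Here $g$ is an endorsement that costs her nothing, and $c$ is an activity that is wasteful in state 0. Payoffs are
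$$u_1=\mathbf 1\{a_1=k\}+3g,\qquad u_2=\mathbf 1\{a_1=k\}-\tfrac c2\,\mathbf 1\{k=0\}.$$
Thus $m_1\le1$ and $m_2(p)=\min\{p,1-p\}$. Assumption 1 holds with $\gamma^k$ given by $a_1=k$, $g=1$, and $c=0$. ▲

**Proposition 4.** *In Example 1, let $0<p<1/2$. As $\delta\to1$, the infimum of the client's PBE payoffs converges to*
$$W(p)=\frac p2-\frac{1-2p}{2}\tanh\frac{p}{1-p}.$$
*If (D3) is deleted from Definition 2, every vector generated at $p$ gives her at least $p/2$.*

*Proof.* By Proposition 1, the first assertion is $\ell_2^F(p)=W(p)$. Use the formula for $W$ on $[0,1/2]$, and set $W(p)=(1-p)/2$ on $[1/2,1]$.

For $p<1$, let $o=p/(1-p)$ be the odds. Call a payoff of the client *scaled* when it is divided by $1-p$. A continuous function of $p$ is convex, or affine, exactly when its scaled version is convex, or affine, in $o$.

For $b\in(0,2]$ and $o\in[0,1]$, define
$$\chi_b=\frac1{1+e^{-bo}},\qquad y_b=\tfrac12-(1-o)\chi_b,\qquad\mu_b=2(o-y_b)=1-2(1-o)(1-\chi_b).$$
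Then $\mu_b\in[0,1]$ and
$$y_b'=\chi_b-b(1-o)\chi_b(1-\chi_b)=\mu_b\chi_b+(2-b)(1-o)\chi_b(1-\chi_b).\tag{11}$$
The scaled version of $W$ is $y_2$ on $[0,1]$ and $1/2$ on $[1,\infty)$. Since $\chi_2$ is strictly increasing and concave, $y_2$ is strictly convex. Also $y_2(0)=y_2'(0)=0$.

**Lower bound.** Define
$$\xi(v)=\tfrac12\big(1+v_1(1)-v_1(0)\big),\qquad P(\xi,p)=(1-p)(\tfrac12-\xi)+p\xi.$$
Under nonrevealing play, $\xi(v)$ is the probability of treatment 1. Every $v\in V(p)$ satisfies
$$v_2\ge P(\xi(v),p),\qquad\text{and}\qquad\xi(v)\ge0\ \text{ if }p<1.\tag{12}$$
Let $Z(p)$ be the convex set of vectors that satisfy (12) and $v_2\ge W(p)$. We show $\Phi Z\subseteq Z$, which implies $F\subseteq Z$.

For every real $\xi$, the function $J_\xi=\max\{P(\xi,\cdot),W\}$ is convex. Indeed, its scaled version is convex on each side of $o=1$. At $o=1$ both functions equal $1/2$, so the maximum has left slope at most $\xi$ and right slope at least $\xi$. All branches of a disclosure share the same $\xi$, and at $p<1$ some branch has $p_s<1$. Hence disclosures preserve $Z$.

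Now let $v$ be supported by $Z$ at $p$, and write $\xi=\xi(v)$. By (S1), $v$ satisfies (12). Suppose $v_2<W(p)$. Then (12) excludes $p\in[1/2,1)$. Conditions (D1) and (D2) fail, so (D3) holds. This excludes $p=1$, where the second term in (2) is nonnegative. Thus $o<1$, and $P(\xi,p)<W(p)$ gives $\xi>\chi_2(o)$.

Put $\mu=\mu_2(o)$. For any $\alpha_1$, the scaled values of $d$ and $f$ are at least $o$ and $o-1/2$. Therefore
$$\mu f+(1-\mu)d\ge W(p).$$
Next consider the scaled version of $\mu J_\xi+(1-\mu)W$ at odds $o'$. For $o'\le1$, it is at least $y_2(o')$. For $o'\ge1$, it is at least
$$\tfrac12+\mu\xi(o'-1)\ge y_2(1)+y_2'(o)(o'-1),$$
by (11). It thus lies above the tangent to $y_2$ at $o$. Consequently, the average of $\mu J_\xi+(1-\mu)W$ over any splitting of $p$ is at least $W(p)$.

Weight the two terms in (2) by $\mu$ and $1-\mu$. The two bounds give $v_2>W(p)$, a contradiction.

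Without (D3), replace $W$ by $\min\{p,1-p\}/2$. The argument for disclosures is unchanged, and (D1) and (D2) each preserve the bound directly. This proves the second assertion.

**Upper bound.** For $\xi\in(0,1)$, consider vectors whose first block is $(5/2-\xi,\ 3/2+\xi)$. They satisfy (S2). For $p<1$, such a vector lies in $\operatorname{int}V(p)$ if
$$P(\xi,p)<v_2<P(\xi,p)+(1-p)/2.\tag{13}$$
For $p=1$, it lies in $\operatorname{int}V(1)$, and hence in $F(1)$, if $\xi<v_2<1$. To see this, let treatment 1 have probability $v_2$ and choose the probability of endorsement to give type 1 his payoff. Type 0 then receives strictly less than $5/2-\xi$. These observations and (D2) give $\ell_2^F(0)=\ell_2^F(1)=0$.

Fix $b<2$ and $\bar o\in(0,1)$. By (11), $\mu_b\chi_b<y_b'<\chi_b$ on $[0,\bar o]$. Take a uniform grid on this interval with step $\Delta<1/2$ so fine that
$$\zeta:=\frac{y_b(o)-y_b(o-\Delta)}{\Delta}\in\big(\mu_b(o)\chi_b(o),\ \chi_b(o)\big)$$
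at every positive grid point. We show by induction that the scaled value of $\ell_2^F$ is at most $y_b$ on the grid. This holds at $0$.

Suppose it holds at $o-\Delta$. Put $\xi=\chi_b(o)$, $y=y_b(o)$, and $\mu=\mu_b(o)$. At odds $o-\Delta$, scaled payoffs slightly above $y-\Delta\zeta$ satisfy (13) and (D1). The corresponding vectors thus lie in $F$.

Split the belief with odds $o$ into odds $o-\Delta$ and certainty of state 1. In scaled terms, this splits the masses $(1,o)$ into $(1,o-\Delta)$ and $(0,\Delta)$. We obtain disclosures with scaled value arbitrarily close to $y+\Delta(\xi-\zeta)$. The scaled average of $\ell_2^F$ over the two branches is at most $y-\Delta\zeta$.

Let $\alpha_1$ be treatment 1, so that the scaled values of $f$ and $d$ are $o-1/2$ and $o$. Choose $\sigma$ with $\sigma/2=(1-\sigma)\Delta\xi$. Up to an arbitrarily small error, both scaled terms in (2) are at most
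$$y+(1-\sigma)\Delta(\mu\xi-\zeta)<y.$$
Scaled payoffs slightly above $y$ therefore satisfy (13) and (D3), which completes the induction. Letting $b\to2$ gives $\ell_2^F\le W$ on $(0,1/2)$. ∎

The construction has a simple interpretation. The expert always prescribes treatment 1, and the client undertakes the wasteful activity. At a random time, the expert may reveal that the state is 1. If the client has just complied, she then receives a high payoff, which his incentives make unavoidable. If she has just deviated, she receives almost nothing.

### 3.2 Other Environments

#### Known Own Payoffs

If the uninformed players know their own payoffs, their minmax values do not depend on the belief. Leaks and endogenous punishment levels then play no role. Convexity is enough for this conclusion.

**Corollary 1.** *Suppose $m_i$ is convex for every $i\ge2$. Then $F$ is unchanged if (D1) and (D3) are deleted.*

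*Proof.* Suppose $\ell_i^X\ge m_i$. By Jensen's inequality, disclosure values at $p$ give $i$ at least $m_i(p)$, and the second term in (2) is also at least $m_i(p)$. Hence (D1) and (D3) each imply (D2), and $\ell_i^{\Phi X}\ge m_i$. Apply induction from $X=\emptyset$. ∎

What remains is an alternation of disclosure and individually rational nonrevealing play, as in Pęski (2014).

#### Cheap Talk

So far, players communicate only through their actions. Suppose now that player 1 also sends a public message together with his action.

**Corollary 2.** *With any finite set of at least two messages, Proposition 1 holds with the support restriction in (D3) removed. In particular, two messages achieve the same limit as any larger finite set.*

*Proof.* Treat action–message pairs as actions. This changes neither $V$, nor the minmax values, nor Assumption 1. Every mixed action can now be combined with a fixed message, which leaves some pair unused. ∎

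#### Nash Equilibrium

With known own payoffs and his interiority assumption, Pęski (2014) finds that sequential rationality does not restrict limit payoffs. That conclusion fails with interdependent values, even under Assumption 1.

**Corollary 3.** *In Example 1 with $0<p\le1/3$, the infimum of the client's Nash payoffs tends to $0$. The infimum of her PBE payoffs tends to $W(p)>0$.*

*Proof.* The client can guarantee $0$. Let both types choose treatment 1. Let the client endorse, and let her choose $c=1$ on a public event of probability $\theta$. Her payoff $p-(1-p)\theta/2$ can be made positive and arbitrarily small.

If she deviates first, the expert chooses the wrong treatment forever, which holds her to $0$. If he deviates first, she never endorses again, which lowers his continuation payoff from at least $3$ to at most $1$. This is a Nash equilibrium for $\delta$ close to one. Finally, $W(p)>0$ because $y_2$ is strictly convex with $y_2(0)=y_2'(0)=0$. ∎

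## 4 Final Remarks

When one player's information matters to the others, individual rationality is itself an equilibrium object. We showed that the payoff set of patient players nevertheless has a limit under an interiority condition, and that disclosure, nonrevealing play, and leaks generate it.

Two questions remain open. The first is what can be said when Assumption 1 fails. Proposition 2 still applies then, but the converse is not established. The second concerns several informed players. Our leak is timed by one player's private randomization. Several players may be willing to reveal only simultaneously, and with public moves they cannot agree on a date without the deviator learning it.

## References

Abreu, D., D. Pearce, and E. Stacchetti (1990). "Toward a theory of discounted repeated games with imperfect monitoring." *Econometrica* 58, 1041–1063.

Aumann, R. J. and M. Maschler (1995). *Repeated Games with Incomplete Information.* With the collaboration of R. E. Stearns. MIT Press.

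Balzer, B. and J. Schneider (2022). "Mechanism design with informational punishment." arXiv preprint.

Bergin, J. (1989). "A characterization of sequential equilibrium strategies in infinitely repeated incomplete information games." *Journal of Economic Theory* 47, 51–65.

Cripps, M. W. and J. P. Thomas (2003). "Some asymptotic results in discounted repeated games of one-sided incomplete information." *Mathematics of Operations Research* 28, 433–462.

Fudenberg, D. and D. K. Levine (1994). "Efficiency and observability with long-run and short-run players." *Journal of Economic Theory* 62, 103–135.

Fudenberg, D., D. K. Levine, and E. Maskin (1994). "The folk theorem with imperfect public information." *Econometrica* 62, 997–1039.

Fudenberg, D. and E. Maskin (1986). "The folk theorem in repeated games with discounting or with incomplete information." *Econometrica* 54, 533–554.

Hart, S. (1985). "Nonzero-sum two-person repeated games with incomplete information." *Mathematics of Operations Research* 10, 117–153.

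Hörner, J. and S. Lovo (2009). "Belief-free equilibria in games with incomplete information." *Econometrica* 77, 453–487.

Hörner, J., S. Lovo, and T. Tomala (2011). "Belief-free equilibria in games with incomplete information: Characterization and existence." *Journal of Economic Theory* 146, 1770–1795.

Hörner, J., S. Takahashi, and N. Vieille (2015). "Truthful equilibria in dynamic Bayesian games." *Econometrica* 83, 1795–1848.

Luo, D. and A. Wolitzky (2026). "Folk theorems for social learning." arXiv:2611.25280.

Pęski, M. (2008). "Repeated games with incomplete information on one side." *Theoretical Economics* 3, 29–84.

Pęski, M. (2014). "Repeated games with incomplete information and discounting." *Theoretical Economics* 9, 651–694.
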